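\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\one{\mathbf 1}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{A central limit theorem for making squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Integers are drawn independently and uniformly from $[1,x]$ until the product of some of them is a square. Pomerance's problem is to determine the number $T$ of draws. Balister, Bollob\'as and Morris showed that $T\sim e^{-\gamma}J$ with high probability, for an explicit function $J=J(x)$. We determine the critical window and the limit law: $T$ is asymptotically Gaussian, on an explicit scale of size $J^{3/4+o(1)}$. We also find the second order term in the threshold, and an asymptotic formula for the number of factors in the first square.
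\end{abstract}
\maketitle

\section{Introduction}

Several factoring algorithms, among them Dixon's method and the quadratic sieve, generate integers until some of them multiply to a square. In 1994 Pomerance \cite{P1} proposed the following model for this step. Choose $a_1,a_2,\ldots$ independently and uniformly from $\{1,\ldots,x\}$, and let $T$ be the least integer such that $\prod_{i\in I}a_i$ is a square for some non-empty $I\subseteq\{1,\ldots,T\}$. The set $I$ is then unique. The problem is to understand the distribution of $T$ as $x\to\infty$.

Let $\Psi(x,y)$ count the $y$-smooth integers up to $x$, and put
$$
J(y)=\frac{x\,\pi(y)}{\Psi(x,y)},\qquad J=J(y_0)=\min_{y\ge2}J(y).
$$
It is known that $\log y_0\sim(\frac12\log x\log\log x)^{1/2}$ and $J=y_0^{2+o(1)}$. An argument of Schroeppel gives $T\le(1+o(1))J$ with high probability, that is, with probability tending to $1$. Pomerance \cite{P2} proved that $T\ge J^{1-o(1)}$, and conjectured that the threshold is sharp. Croot, Granville, Pemantle and Tetali \cite{CGPT} placed $T/J$ between $\frac\pi4e^{-\gamma}-o(1)$ and $e^{-\gamma}+o(1)$, where $\gamma$ is Euler's constant. Balister, Bollob\'as and Morris \cite{BBM} then showed that
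\begin{equation}\label{bbm}
T=(e^{-\gamma}+o(1))J\qquad\text{with high probability.}
\end{equation}
This bounds the width of the transition by $o(J)$, and leaves open both the true width and the distribution of $T$ inside the window. Our main result determines them.

\begin{theorem}\label{main}
Put
$$
\sigma=J\Big(\frac{(2-\log4)e^{-\gamma}}{\pi(y_0)}\Big)^{1/2}.
$$
There is a deterministic quantity $\tau=\tau(x)$ such that $(T-\tau)/\sigma$ converges in distribution to a normal random variable with mean $0$ and variance $1$.
\end{theorem}

Thus the window has width $J^{3/4+o(1)}$. One may take $\tau$ to be the median of $T$, and our second result locates it.

\begin{theorem}\label{loc}
The quantity $\tau$ satisfies
$$
\tau=e^{-\gamma}J\Big(1-\Big(\frac{\pi^2}{12}+o(1)\Big)\frac{\log y_0}{\log x}\Big).
$$
\end{theorem}

More precisely, we show that $\tau$ equals the minimum in the explicit extremal problem \eqref{taustar}, up to a relative error that is a negative power of $J$. We do not obtain a formula for $\tau$ that is accurate to within $o(\sigma)$. Our arguments do not use \eqref{bbm}, and so they also give a new and much shorter proof of it.

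One may also ask how many integers go into the first square. Croot, Granville, Pemantle and Tetali \cite{CGPT0,CGPT} showed that $|I|=y_0\exp(O(\sqrt{\log y_0}))$ with high probability. We give an asymptotic formula.

\begin{theorem}\label{size}
With high probability, $|I|=(\frac12e^{-\gamma}+o(1))\,\pi(y_0)$.
\end{theorem}

The proof in \cite{BBM} tracks the $2$-core of a random hypergraph. We work instead with the nullity of the matrix of exponents modulo $2$, after deleting the columns of the primes up to $w=y_0^{0.999}$. These columns act like random linear conditions, so a square appears when the nullity of the remaining matrix reaches about $\pi(w)$. Convexity determines the mean of this nullity, and the martingale central limit theorem determines its fluctuations.

Several ingredients have precedents. The convexity we use is due to Dughmi, Roughgarden and Yan \cite{DRY}. Frozen variables and perturbation by random unit rows come from work of Montanari \cite{Mon} and of Coja-Oghlan, Erg\"ur, Gao, Hetterich and Rolvien \cite{CEGHR}. Our extremal problem is the analogue of the rank formula in \cite{CEGHR} and of the XORSAT threshold of Dubois and Mandler \cite{DM}. The small primes play the part of the precode in a Raptor code \cite{Sho}.

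Section~\ref{sec:poisson} develops general facts on matrices whose rows form a Poisson process. Section~\ref{sec:smooth} gives the estimates for smooth numbers that we need, and Section~\ref{sec:reduce} removes the small primes. We solve the extremal problem in Section~\ref{sec:extremal}, and relate it to the random matrix in Section~\ref{sec:frozen}. Theorems~\ref{main} and~\ref{loc} are proved in Section~\ref{sec:clt}, and Theorem~\ref{size} in Section~\ref{sec:size}.

\section{The nullity of a Poisson matrix}\label{sec:poisson}

Let $V$ be a finite set, whose subsets we regard as vectors in $\mathbb F_2^V$. For $\theta\in\mathbb R^V$ and $S\subseteq V$ write $\theta^S=\prod_{p\in S}\theta_p$, and let $\one_S\in\mathbb R^V$ be the indicator of $S$.

Let $A$ be a finite list of subsets of $V$, called \emph{rows}. We write $\spn A$ for its span, $\ker A$ for the space of sublists with sum zero, and $\nu(A)=\dim\ker A$. Let $R(A)$ be the set of rows that occur in some member of $\ker A$. A row $\{p\}$ is called a \emph{pin}, and the elements of
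$$
F(A)=\{p\in V:\{p\}\in\spn A\}
$$
are called \emph{frozen}.

Suppose that $A$ contains a Poisson number of copies of each $S$, independently, with mean $\kappa(S)$. Put $N(\kappa)=\E\,\nu(A)$. Adding a row $S$ raises $\nu$ by $1$ if $S\in\spn A$, and otherwise leaves it unchanged. Hence
\begin{equation}\label{deriv}
\partial_SN=\P(S\in\spn A),\qquad
\partial_S\partial_{S'}N=\P(S+S'\in\spn A,\ S\notin\spn A).
\end{equation}
The Hessian form at a vector $(c_S)$ is $\E\sum_C(\sum_{S\in C}c_S)^2$, where $C$ runs over the non-zero cosets of $\spn A$. So $N$ is convex, as in \cite{DRY}. The events $p\in F(A)$ are increasing, so Harris's inequality gives
\begin{equation}\label{harris}
\P(S\in\spn A)\ge\P(S\subseteq F(A))\ge\prod_{p\in S}\P(p\in F(A)).
\end{equation}
We refer to \cite{LP} for this inequality, and for the Mecke formula used below.

Now fix a finite measure $\mu$ on the subsets of $V$. Let each $S$ arrive at rate $\mu(S)$, and let $A_t$ list the arrivals up to time $t$. Write
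$$
N(t)=N(t\mu),\qquad R_t=R(A_t),\qquad \theta_p(t)=\P(p\in F(A_t)),
$$
so that $N'(t)=\E\,\mu(\spn{A_t})$. Define
$$
G(\theta)=\sum_S\mu(S)\theta^S,\qquad h(s)=s+(1-s)\log(1-s),
$$
and note that $s^2/2\le h(s)\le1$ on $[0,1]$.

\begin{lemma}\label{sandwich}
For all $t>0$ and $\theta\in[0,1]^V$,
$$
tG(\theta)-\sum_ph(\theta_p)\le N(t)\le tN'(t)-\sum_ph(\theta_p(t)).
$$
\end{lemma}

\begin{proof}
Regard $\lambda\in[0,\infty)^V$ as an intensity supported on pins. Then $N(\lambda)=\sum_p(\lambda_p-1+e^{-\lambda_p})$, so for $\theta\in[0,1)^V$
\begin{equation}\label{legendre}
\min_\lambda\,(N(\lambda)-\lambda\cdot\theta)=-\sum_ph(\theta_p).
\end{equation}
Convexity and \eqref{deriv} give $N(\lambda)\ge N(t)+\lambda\cdot\theta(t)-tN'(t)$. The upper bound follows from \eqref{legendre}.

For the lower bound we may assume that $\theta\in[0,1)^V$. Put
$$
\phi(t)=\min_\lambda\,(N(t\mu+\lambda)-\lambda\cdot\theta).
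$$
The minimum is attained, since $N(t\mu+\lambda)\ge\sum_p(\lambda_p-1)$. At a minimizer the derivative in each $\lambda_p$ is non-negative, so $p$ is frozen with probability at least $\theta_p$. By \eqref{harris} we have $\partial_tN(t\mu+\lambda)\ge G(\theta)$ there. Using the same $\lambda$ at slightly earlier times, we see that the lower left derivative of $\phi$ is at least $G(\theta)$. As $\phi$ is Lipschitz, $N(t)\ge\phi(t)\ge\phi(0)+tG(\theta)$, and \eqref{legendre} completes the proof.
\end{proof}

The two bounds nearly meet if $N'(t)$ is close to $G(\theta(t))$. The next lemma will let us verify this.

\begin{lemma}\label{pins}
Fix a list $A$, and add pins $\{p\}$ to it at rates $q_p>0$. Let $Z(s)$ be the sum of $q_p$ over those $p$ that are frozen at time $s$. Then
$$
\sum_{S\in\spn A}q^S\le\E\,e^{Z(1)}.
$$
\end{lemma}

\begin{proof}
Let $k$ be the increase in the nullity up to time $1$. Exactly $2^k$ sublists of the added pins have their sum in $\spn A$. The expected number of sublists consisting of one pin at each element of $S$ is $q^S$. So the left side is at most $\E\,2^k$.

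Now $k$ counts the pins that fall on an element which is already frozen, and these do not alter the span. Given the whole trajectory of the span, $k$ is therefore Poisson with mean $\int_0^1Z(s)\,ds$. Thus $\E\,2^k=\E\exp(\int_0^1Z(s)\,ds)$, and $Z$ is increasing.
\end{proof}

Call two distinct rows in $R(A)$ \emph{twins} if every member of $\ker A$ contains both or neither.

\begin{lemma}\label{support}
We have $\E|R_t|=tN'(t)$, and the expected number of ordered pairs of twins in $A_t$ is $t^2N''(t)$. Moreover
$$
\E\big(|R_t|-t\mu(\spn{A_t})\big)^2=tN'(t)+t^2N''(t).
$$
\end{lemma}

\begin{proof}
A row $S$ added to $A$ belongs to a member of the new kernel precisely when $S\in\spn A$. Two added rows $S,S'$ both do so precisely when either both lie in $\spn A$, or $S+S'\in\spn A$ and $S\notin\spn A$. They are twins exactly in the second case. The Mecke formula now gives the first two assertions, and
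$$
\E|R_t|^2=tN'(t)+t^2\,\E[\mu(\spn{A_t})^2]+t^2N''(t).
$$
It also gives $\E[|R_t|\mu(\spn{A_t})]=t\,\E[\mu(\spn{A_t})^2]$, because adding a row from the span does not change the span. The last assertion follows.
\end{proof}

For $0\le s\le t$, let $A_t^s$ be a copy of $A_t$ with the same arrivals up to time $s$ and independent arrivals afterwards. Put
\begin{equation}\label{W}
W_t=\int_0^t\E\big[\mu(\spn{A_t}\cap\spn{A_t^s})\,\big|\,A_s\big]\,ds.
\end{equation}

\begin{lemma}\label{mart}
{\rm(i)} If the expected number of rows of $A_t$ is at most $U$, then for $0\le v\le U$ we have $\P(|\nu(A_t)-N(t)|\ge v)\le2e^{-v^2/(3U)}$.

{\rm(ii)} Consider a sequence of such models, and numbers $v\to\infty$ with $W_t/v^2\to1$ in probability. Then $(\nu(A_t)-N(t))/v$ converges in distribution to a standard normal random variable.
\end{lemma}

\begin{proof}
The martingale $\E[\nu(A_t)\mid A_s]$ jumps by $\P(S\in\spn{A_t}\mid A_{s-})\in[0,1]$ when $S$ arrives at time $s$. Between arrivals it is continuous and of bounded variation. Its predictable quadratic variation at time $t$ is therefore
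$$
\int_0^t\sum_S\mu(S)\,\P(S\in\spn{A_t}\mid A_s)^2\,ds=W_t\le U.
$$
Part (i) is now Bernstein's inequality for martingales. Part (ii) is the central limit theorem for martingales with bounded jumps \cite[\S VIII.3]{JS}.
\end{proof}

\section{Estimates for smooth numbers}\label{sec:smooth}

From now on put
$$
L=\log y_0,\qquad g(y)=\Psi(x,y)/x,\qquad g=g(y_0),\qquad M=e^{-\gamma}\pi(y_0).
$$
The parameter $y$ will always lie in $[y_0^{1/3},y_0^5]$, so that $u=\log x/\log y\asymp L/\log L$.

Let $\rho$ be the Dickman function, and put $r=-\rho'/\rho$. For $v>1$ define $\xi=\xi(v)>0$ by $e^\xi=1+v\xi$, so that $\xi(v)\sim\log v$ and $\xi'(v)\sim1/v$. The function $r$ is increasing \cite[proof of Lemma 1]{Hil}. For large $v$ one has \cite[Chapter III.5]{Ten}
\begin{equation}\label{rho}
r(v)=\xi(v)\Big(1+O\Big(\frac1v\Big)\Big),\qquad
\rho(v)\asymp\frac1{\sqrt v}\exp\Big(-v\xi+\int_0^\xi\frac{e^s-1}s\,ds\Big).
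\end{equation}
Write $v=\log X/\log y$. Hildebrand's theorem \cite{Hil} gives $\Psi(X,y)\sim X\rho(v)$ uniformly for $y\le X\le x$. In particular
\begin{equation}\label{crude}
g(y_0^\beta)=y_0^{-1/\beta+o(1)},\qquad
\Psi(X/d,y)\gg\Psi(X,y)/d\quad(1\le d\le X\le x).
\end{equation}
For $\sqrt x\le X\le x$, the expansion of Saias \cite{Sai} gives
\begin{equation}\label{saias}
\Psi(X,y)=X\rho(v)\Big(1+\frac{(1-\gamma)r(v)}{\log y}+O\Big(\frac{\log^2L}{L^2}\Big)\Big).
\end{equation}

Put $\alpha(y)=1-\xi(u)/\log y$, so that $y^{1-\alpha(y)}\asymp L$. Let $\zeta(s,y)=\prod_{p\le y}(1-p^{-s})^{-1}$. By the prime number theorem, $\log\zeta(\alpha(y),y)=\log\log y+\int_0^{\xi(u)}(e^s-1)s^{-1}ds+O(1)$. Using \eqref{rho} for the first estimate, we get
\begin{equation}\label{rankin}
x^{\alpha(y)-1}\zeta(\alpha(y),y)\ll L^2g(y),\qquad
\sum_{p>y}p^{-2\alpha(y)}\ll\frac1{\pi(y)}.
\end{equation}

\begin{lemma}\label{convex}
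There is a constant $c>0$ such that
$$
\log\frac{J(y)}J\ge\frac cL\Big(\log\frac y{y_0}\Big)^2-O(L^{-3/2}).
$$
\end{lemma}

\begin{proof}
For $s\in[L/3,5L]$ let $u=(\log x)/s$ and $\chi(s)=s-\log s-\log\rho(u)$. Since $r$ is increasing, $\chi''(s)\ge2ur(u)/s^2\gg1/L$. By \eqref{rho}, \eqref{saias} and the prime number theorem,
$$
\log J(e^s)-\chi(s)=\frac{1-(1-\gamma)\xi(u)}s+O\Big(\frac{\log^2L}{L^2}\Big).
$$
The first term on the right has derivative $O(L^{-2}\log L)$. If $s_0$ minimizes $\chi$, it follows that for some $c'>0$
$$
\log\frac{J(e^s)}J\ge\log\frac{J(e^s)}{J(e^{s_0})}\ge\frac{c'(s-s_0)^2}L-O(L^{-3/2}).
$$
Taking $s=L$ shows that $(L-s_0)^2\ll L^{-1/2}$, and the lemma follows.
\end{proof}

We now specify the model of Section~\ref{sec:poisson}. Set
$$
\eta=10^{-3},\qquad w=y_0^{1-\eta},\qquad Y=y_0^5,\qquad V=\{p\text{ prime}:w<p\le Y\}.
$$
Let $S(a)$ be the set of primes in $V$ that divide $a$ to an odd power, and let
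$$
\mu(S)=\frac1x\,\#\{a\le x:\ a\text{ is $Y$-smooth},\ S(a)=S\}.
$$
Write $\alpha=\alpha(y_0)$ and $q_p=p^{-\alpha}$, and give $\mathbb R^V$ the norm $\|\theta\|=\sum_pq_p|\theta_p|$. Let $\one_y$ be the indicator of $V\cap[1,y]$. Since $y_0^{1-\alpha}\sim L$, for $p\in V$ we have
\begin{equation}\label{q}
q_p\le L^6/p,\qquad\sum_{p\in V}q_p\le L^6,\qquad\sum_{p\in V}q_p^2\le y_0^{-1/2}.
\end{equation}
Rankin's trick and \eqref{rankin} give, with $B=2x^{\alpha-1}\zeta(\alpha,w)$,
\begin{equation}\label{dom}
\mu(S)\le Bq^S,\qquad B\exp(q\cdot\one_{y_0})\ll L^2g.
\end{equation}

If $|\log(y/y_0)|\le L^{3/5}$ then $\alpha(y)-\alpha\ll L^{-7/5}\log L$. In that range $p^{-\alpha(y)}\sim q_p$ uniformly on $V$, and $y^{1-\alpha}\sim L$.

\begin{lemma}\label{local}
Suppose that $|\log(y/y_0)|\le L^{3/5}$, that $\theta\in[0,1]^V$, and that $\delta=\theta-\one_y$ satisfies $\|\delta\|\le C$. Put $\Delta=q\cdot\delta$ and $\Lambda=\sum_pq_p|\delta_p\log(p/y)|$, so that $\Lambda\ll_CL$. Then
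$$
G(\theta)=g(y)\Big(e^\Delta+O_C\big(|\Delta|L^{-1/3}+(1+\Lambda)L^{-4/3}\big)\Big).
$$
Moreover $\partial_pG(\theta)=g(y)q_p(e^\Delta+O_C(L^{-1/3}))$ for every $p\in V$.
\end{lemma}

\begin{proof}
As $G$ is multilinear, $G(\theta)=\sum_{D\subseteq V}\delta^D\partial_DG(\one_y)$. Put $k=|D|$ and $d=\prod_{p\in D}p$. The number $x\,\partial_DG(\one_y)$ counts the $Y$-smooth $a\le x$ with $D\subseteq S(a)\subseteq D\cup[1,y]$. Each such $a$ has the form $dbc^2$, where $b$ is $y$-smooth and all prime factors of $c$ exceed $y$. Conversely $db\le x$ is counted whenever $b$ is $y$-smooth and coprime to $d$.

Rankin's trick with \eqref{rankin} therefore gives $\partial_DG(\one_y)\ll L^22^kg(y)q^D$. So the terms with $k>\log L$ contribute
$$
\ll L^2g(y)\sum_{k>\log L}\frac{(2C)^k}{k!}\ll_C L^{-2}g(y).
$$
For $k\le1+\log L$, we apply the same trick to the terms with $c>1$ or $(b,d)>1$, and obtain
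$$
\partial_DG(\one_y)=\Psi(x/d,y)/x+O(y_0^{-1/2}g(y)q^D).
$$
By \eqref{saias}, with $v=\log d/\log y$ this equals $g(y)q^D(e^{\varphi(v)}+O(L^{-3/2}))$, where
$$
\varphi(v)=\int_0^v\big(r(u-s)-(1-\alpha)\log y\big)\,ds.
$$
For $v\ll\log L$ the integrand is $O(L^{-2/5}\log L)$, by \eqref{rho}. Hence $\varphi$ and $\varphi'$ are both $O(L^{-1/3})$. Also $|v-k|\ll L^{-1}\sum_{p\in D}|\log(p/y)|$. Replacing $\varphi(v)$ by $\varphi(k)$ and summing over $D$, we find
$$
\frac{G(\theta)}{g(y)}=\sum_{k\le\log L}e^{\varphi(k)}\sum_{|D|=k}\delta^Dq^D+O_C\big((1+\Lambda)L^{-4/3}\big).
$$
Since $\max_p q_p\le y_0^{-1/2}$, the inner sums may be replaced by $\Delta^k/k!$ with total error $O_C(y_0^{-1/2})$. The first assertion follows because $\varphi(0)=0$. The second follows from the same estimates, applied to $\partial_pG(\theta)=\sum_{D\not\ni p}\delta^D\partial_{D\cup\{p\}}G(\one_y)$.
\end{proof}

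\section{Removing the small primes}\label{sec:reduce}

Let $a_1,a_2,\ldots$ arrive at the points of an independent Poisson process of rate $1$, and let $\widetilde T$ be the arrival time of $a_T$. The rows $S(a_i)$ of the $Y$-smooth arrivals form the process $A_t$.

Write each $Y$-smooth $a$ as $mb$, where $m$ is $w$-smooth and $b$ is composed of primes in $V$. Call $a$ \emph{good} if $b\le x/w$. Call a set of $Y$-smooth arrivals \emph{heavy} if it has at least $\frac12y_0^{1-\eta/2}$ good members. We begin with a first moment estimate in the spirit of \cite{CGPT}.

\begin{lemma}\label{first}
For $t\le2J$ we have
\begin{equation}\label{apriori}
tN'(t)=\E|R_t|\le3y_0\exp(L^{2/3}).
\end{equation}
With high probability, every non-empty set of arrivals up to time $2J$ whose product is a square consists of $Y$-smooth numbers and is heavy.
\end{lemma}

\begin{proof}
We may take $t=2J$. The probability that some prime $p>Y$ divides two arrivals, or that its square divides one, is $O(J^2/Y)=o(1)$. So we consider only $Y$-smooth arrivals. If $k\ge y_0^3$, the expected number of all sets of $k$ arrivals is at most $(et/k)^k\le2^{-k}$.

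For $k<y_0^3$, choose $y$ with $\pi(y)=\max(k,\lceil y_0^{1/3}\rceil)$, and put $s=\alpha(y)$. By Rankin's trick, the expected number of $k$-sets with square product is at most
$$
\frac{t^k}{k!}\,x^{k(s-1)}\prod_{p\le Y}\frac{(1-p^{-s})^{-k}+(1+p^{-s})^{-k}}2.
$$
Bound the factor at $p$ by $(1-p^{-s})^{-k}$ if $p\le y$, and by $\exp(O(k^2p^{-2s}))$ if $p>y$. By \eqref{rankin} the result is at most
\begin{equation}\label{moment}
\big(CL^2Jg(y)/k\big)^k
\end{equation}
for an absolute constant $C$. When $y\ge w$ we have used no parity condition at the primes up to $w$. In that case \eqref{moment} also bounds the expected number of members of $\ker A_t$ of size $k$.

For $k>y_0^{1/3}$ we have $g(y)/k=1/J(y)$. By Lemma~\ref{convex}, \eqref{moment} is at most $2^{-k}$ once $k\ge y_0\exp(L^{2/3})$. The members of $\ker A_t$ have average size $|R_t|/2$, so one of them is at least this large. This proves \eqref{apriori}.

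For $k\le y_0^{1-\eta/2}$, \eqref{moment} is at most $y_0^{-c'k}$ for some constant $c'>0$. This follows from \eqref{crude} if $k\le y_0^{1/3}$, and from Lemma~\ref{convex} otherwise. So with high probability there are no square products of these sizes.

Finally let $y_0^{1-\eta/2}<k<y_0^3$, and count the $k$-sets in which at least half of the members are not good. Such members have $m<w$. For each of them we may replace a factor $\zeta(s,w)$ in the argument above by $\sum_{m<w}m^{-s}\ll L^2$. Since $y\le y_0^4$ we have $w^{1-s}\ge L^{0.24}$, and so $\log\zeta(s,w)\ge L^{1/5}$. The expected number of these sets is therefore at most $(L^{O(1)}\exp(-\frac12L^{1/5}))^k$, and the sum over $k$ is $o(1)$.
\end{proof}

Let $\mathcal G$ be the $\sigma$-algebra generated by the times of the $Y$-smooth arrivals and their factors $b$. It determines the process $A_t$, and which sets are heavy.

\begin{lemma}\label{hash}
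Given $\mathcal G$, each heavy member of $\ker A_t$ has a square product with probability at most $2^{1-\pi(w)}$.
\end{lemma}

\begin{proof}
Given $\mathcal G$, the factors $m_i$ are independent, and $m_i$ is uniform among the $w$-smooth integers up to $x/b_i$. The probability in question is
\begin{equation}\label{fourier}
2^{-\pi(w)}\sum_f\prod_i\E f(m_i),
\end{equation}
where $f$ runs over the completely multiplicative functions from the $w$-smooth integers to $\{\pm1\}$.

Suppose that $f(p)=-1$ for exactly $j\ge1$ primes, and let $m$ be uniform among the $w$-smooth integers up to $X$, where $w\le X\le x$. There are $j$ primes $d\le w$ with $f(d)=-1$. There are also $\gg w/L^2\gg j/L$ numbers $d=p_1p_2$ with $p_1,p_2\le\sqrt w$ and $f(d)=1$. Multiply these numbers $d$ by the $w$-smooth integers up to $X/w$ on which $f$ takes its more common value. Each product arises in at most $(2\log x)^2\le L^4$ ways. By \eqref{crude}, $f(m)$ therefore takes each sign with probability $\gg j/(wL^5)$. Hence $|\E f(m)|\le1-j/(wL^6)$.

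This applies to every good arrival, so the sum over $f$ in \eqref{fourier} is at most
$$
1+\sum_{j\ge1}w^j\exp\Big(-\frac{j\,y_0^{\eta/2}}{2L^6}\Big)\le2.\qedhere
$$
\end{proof}

If $\nu(A_t)>\pi(w)$, then linear algebra provides a square product. Together with the last two lemmas and a union bound over $\ker A_t$, this gives, for $t\le2J$,
\begin{equation}\label{reduce}
\P\big(\nu(A_t)>\pi(w)\big)\le\P(\widetilde T\le t)\le\P\big(\nu(A_t)>\pi(w)-L\big)+o(1).
\end{equation}

\section{An extremal problem}\label{sec:extremal}

In view of Lemma~\ref{sandwich} and \eqref{reduce}, define
\begin{equation}\label{taustar}
H(\theta)=\pi(w)+\sum_{p\in V}h(\theta_p),\qquad
\tau_*=\min_{\theta\in[0,1]^V}\frac{H(\theta)}{G(\theta)}.
\end{equation}
We shall show that near minimizers are close to the vector $\theta^*$ given by
$$
\theta_p^*=1-\exp(-e^{-\gamma}y_0/p).
$$

We use repeatedly that, as $s\to0$,
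\begin{equation}\label{mellin}
\int_0^\infty\big(e^{-\lambda}-1_{\lambda<e^{-\gamma}}\big)\lambda^{s-1}\,d\lambda
=\Gamma(s)-\frac{e^{-\gamma s}}s=\frac{\pi^2}{12}s+O(s^2).
\end{equation}
In the variable $\lambda=e^{-\gamma}y_0/p$, the weights $q_p$ converge to the measure $d\lambda/\lambda$, by the prime number theorem. So the case $s=0$ gives
\begin{equation}\label{star}
\|\theta^*-\one_{y_0}\|\ll1,\qquad q\cdot(\theta^*-\one_{y_0})=o(1).
\end{equation}

\begin{proposition}\label{extremal}
We have $\tau_*=e^{-\gamma}J(1-(\pi^2/12+o(1))L/\log x)$. If $H(\theta)/G(\theta)\le\tau_*(1+o(1/L))$, then $\|\theta-\theta^*\|=o(1)$ and $G(\theta)\sim g$.
\end{proposition}

\begin{proof}
\emph{A decomposition of $H$.} For $|\log(y/y_0)|\le L^{3/5}$, put
$$
\lambda_p=(e^{-\gamma}y/p)^\alpha,\qquad\theta_p^y=1-e^{-\lambda_p}.
$$
Then $\lambda_p/q_p=(e^{-\gamma}y)^\alpha\asymp\pi(y)$. Given $\theta$, write $s_p=1-\theta_p$ and $\Delta=q\cdot(\theta-\one_y)$. Direct substitution shows that
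\begin{equation}\label{decomp}
H(\theta)=K(y)+(e^{-\gamma}y)^\alpha\Delta+\sum_{p\in V}D_p,
\end{equation}
where
$$
K(y)=\pi(w)+\sum_{p\in V}\big(1-e^{-\lambda_p}-\lambda_p1_{p>y}\big),\qquad
D_p=s_p\log(s_pe^{\lambda_p})-s_p+e^{-\lambda_p}.
$$
We have the standard inequality $D_p\ge(\sqrt{s_p}-e^{-\lambda_p/2})^2$. If $\lambda_p\ge4$ and $s_p>e^{-\lambda_p/2}$, we also have $D_p\ge\lambda_ps_p/4$. Using the second bound when it applies and the first otherwise, we get
\begin{equation}\label{breg}
\lambda_p|\theta_p-\theta_p^y|\ll D_p+\lambda_pe^{-\lambda_p/4}\sqrt{D_p}.
\end{equation}

By the prime number theorem,
$$
\frac{K(y)}{\pi(y)}=\Xi(\alpha)+\frac{\Xi_1(\alpha)}{\log y}+O(L^{-2}),\qquad
\Xi(\alpha)=e^{-\gamma}\int_0^\infty\big(1-e^{-\lambda^\alpha}-\lambda^\alpha1_{\lambda<e^{-\gamma}}\big)\frac{d\lambda}{\lambda^2},
$$
where $\Xi_1(\alpha)$ is bounded and independent of $y$. Integration by parts and \eqref{mellin} give $\Xi(1)=e^{-\gamma}$. Differentiation under the integral sign and \eqref{mellin} give $\Xi'(1)=e^{-\gamma}\pi^2/12$. Also $1-\alpha\sim L/\log x\sim(\log L)/L$. Therefore, with $c_*=K(y_0)/\pi(y_0)$,
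\begin{equation}\label{cstar}
\frac{K(y)}{\pi(y)}=c_*+O(L^{-7/5}),\qquad
c_*=e^{-\gamma}\Big(1-\Big(\frac{\pi^2}{12}+o(1)\Big)\frac L{\log x}\Big).
\end{equation}

\emph{The upper bound.} Take $y=y_0$ and $\theta_p=1-e^{-b\lambda_p}$ with $b\in[\frac12,2]$. By \eqref{mellin},
$$
\Delta=\frac{y_0^{1-\alpha}}L\Big(\log b+O\Big(\frac{\log L}L\Big)\Big).
$$
So $\Delta=0$ for some $b=1+O(L^{-1}\log L)$. For this choice $\sum_pD_p\ll\pi(y_0)L^{-3/2}$, and $\Lambda\ll1$ in Lemma~\ref{local}. Hence
\begin{equation}\label{upper}
\tau_*\le J\big(c_*+O(L^{-4/3})\big).
\end{equation}

\emph{The lower bound.} Suppose that $H(\theta)/G(\theta)\le J$. Choose $y\in[w,Y]$ with $\pi(y)=\lfloor H(\theta)\rfloor$. Since $\sum_p\theta_p^2\le2H(\theta)$, the Cauchy--Schwarz inequality and \eqref{rankin} give
\begin{equation}\label{tail}
\sum_{p>y}\theta_pp^{-\alpha(y)}\ll1.
\end{equation}
Rankin's trick now gives $G(\theta)\ll x^{\alpha(y)-1}\zeta(\alpha(y),y)\ll L^2g(y)$. Thus $J(y)\ll L^2J$, and Lemma~\ref{convex} shows that $|\log(y/y_0)|\ll\sqrt{L\log L}$. In particular \eqref{tail} holds with $q_p$ in place of $p^{-\alpha(y)}$.

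We claim that $\Delta\ge-1$. Otherwise, increase the coordinates with $p\le y$ until $\Delta=-1$. The new vector is at bounded distance from $\one_y$, by \eqref{tail}. Monotonicity of $G$ and Lemma~\ref{local} then give $G(\theta)\le(e^{-1}+o(1))g(y)$. This contradicts $H(\theta)/G(\theta)\le J\le J(y)$.

It follows that $\|\theta-\one_y\|\ll1$. After changing $y$ by a bounded factor, we may also assume that $|\Delta|\le y_0^{-1/2}$. Apply \eqref{decomp} with this $y$, and put $\epsilon=\pi(y)^{-1}\sum_pD_p$. Then $\epsilon\ll1$, as $H(\theta)\asymp\pi(y)$. We have
$$
\sum_p\lambda_p^2e^{-\lambda_p/2}(1+|\log(p/y)|)^2\ll\pi(y),
$$
so \eqref{breg} and the Cauchy--Schwarz inequality give
$$
\|\theta-\theta^y\|\ll\sqrt\epsilon,\qquad\Lambda\ll1+L\epsilon.
$$
By Lemma~\ref{local}, $G(\theta)=g(y)(1+O(L^{-4/3}+\epsilon L^{-1/3}))$. Combining this with \eqref{decomp}, \eqref{cstar} and Lemma~\ref{convex}, we obtain
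$$
\frac{H(\theta)}{G(\theta)}\ge J\exp\Big(\frac cL\Big(\log\frac y{y_0}\Big)^2\Big)\Big(c_*+\frac\epsilon2-O(L^{-4/3})\Big).
$$
Together with \eqref{upper} and \eqref{cstar}, this gives the formula for $\tau_*$. If $H(\theta)/G(\theta)\le\tau_*(1+o(1/L))$, it also forces $y\sim y_0$ and $\epsilon=o(1)$. Then $\|\theta-\theta^*\|=o(1)$, and $G(\theta)\sim g$ by \eqref{star} and Lemma~\ref{local}.
\end{proof}

\section{The frozen primes near the threshold}\label{sec:frozen}

The function $N(t)$ increases continuously and strictly from $0$ to $\infty$. We define the centre $\tau$ in Theorem~\ref{main} by
$$
N(\tau)=\pi(w).
$$

\begin{proposition}\label{frozen}
We have $\tau=\tau_*(1+O(y_0^{-\eta/2}))$. Moreover, with $\delta=y_0^{-2\eta}$, there are times
$$
t_-\in[(1-2\delta)\tau,(1-\delta)\tau],\qquad t_+\in[(1+\delta)\tau,(1+2\delta)\tau]
$$
such that for $t=t_\pm$
$$
N'(t)\sim g,\qquad\|\theta(t)-\theta^*\|=o(1),\qquad
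\Var(q\cdot\one_{F(A_t)})=o(1),\qquad t^2N''(t)\le y_0^{1.01}.
$$
\end{proposition}

\begin{proof}
The lower bound in Lemma~\ref{sandwich} gives $N(\tau_*)\ge\pi(w)$, so $\tau\le\tau_*\le J$. By convexity $\pi(w)\le\tau N'(J)$, so \eqref{apriori} gives $\tau\ge y_0^{2-\eta-o(1)}$. By \eqref{crude} we have $\mu(\{p\})\ge\Psi(x/p,w)/x\gg g(w)/p$. With \eqref{q}, this yields
\begin{equation}\label{native}
\tau\mu(\{p\})\ge y_0^{1-3\eta}q_p\qquad(p\in V).
\end{equation}

Put $z(t)=q\cdot\theta(t)$ and $t'=t+y_0^{-0.02}\tau$. The function $z$ is increasing and at most $L^6$. On each of the two intervals in the statement, the average of $z(t')-z(t)$ is therefore at most $L^6y_0^{-0.02}/\delta$. By \eqref{apriori}, the average of $t^2N''(t)$ is at most $y_0^{1+o(1)}/\delta$. So each interval contains a time $t$ with
$$
z(t')-z(t)\le y_0^{-0.01},\qquad t^2N''(t)\le y_0^{1.01}.
$$
We take these times as $t_\pm$, and let $t$ be either of them.

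Add pins to $A_t$ at rates $q_p$, and define $Z(s)$ as in Lemma~\ref{pins}. Let $\nu_s$ be the nullity after pins have been added for time $s$, and put $s_0=y_0^{0.977}$. By \eqref{native}, the pins up to time $s_0$ may be taken from among the rows arriving between $t$ and $t'$. Hence
$$
\E(\nu_{s_0}-\nu_1)=\int_1^{s_0}\E Z(s)\,ds\le(s_0-1)z(t').
$$
On the other hand, $\nu_{s_0}-\nu_1$ is at least the number of pins in $(1,s_0]$ that fall on primes frozen at time $1$. This number is conditionally Poisson with mean $(s_0-1)Z(1)$.

The expected total number of rows is at most $tg(Y)+s_0L^6\le y_0^{1.8+o(1)}$. By Lemma~\ref{mart}(i), outside an event of probability $O(\exp(-y_0^{0.03}))$ both $\nu_1$ and $\nu_{s_0}$ are within $y_0^{0.92}$ of their means. The same holds for the Poisson variable and its conditional mean. Outside these events,
$$
Z(0)\le Z(1)\le z(t')+O(y_0^{0.92}/s_0)\le z(t)+2y_0^{-0.01}.
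$$
Since $\E Z(0)=z(t)$ and $0\le Z(s)\le L^6$, we conclude that
$$
\Var Z(0)\le L^6\,\E|Z(0)-z(t)|=o(1),\qquad
\E\,e^{Z(1)}\le e^{z(t)}\big(1+O(y_0^{-0.01})\big).
$$
The first of these is the variance bound in the statement.

By \eqref{harris}, each difference $\P(S\in\spn{A_t})-\theta(t)^S$ is non-negative. We may therefore apply \eqref{dom} term by term. With Lemma~\ref{pins} and \eqref{q}, this gives
$$
0\le N'(t)-G(\theta(t))\le B\Big(\E\,e^{Z(1)}-\prod_p(1+q_p\theta_p(t))\Big)\ll Be^{z(t)}y_0^{-0.01}.
$$
Lemma~\ref{sandwich} and \eqref{apriori} show that $\sum_p\theta_p(t)^2\le6y_0\exp(L^{2/3})$. By the Cauchy--Schwarz inequality, the primes above $y_0\exp(2L^{2/3})$ contribute $o(1)$ to $z(t)$. Hence $z(t)\le q\cdot\one_{y_0}+O(L^{2/3})$, and \eqref{dom} yields
\begin{equation}\label{factor}
0\le N'(t)-G(\theta(t))\le g\,y_0^{-0.01+o(1)}.
\end{equation}

By \eqref{apriori} we have $|N(t)-\pi(w)|\le\delta y_0^{1+o(1)}$. The upper bound in Lemma~\ref{sandwich} and \eqref{factor} now give
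$$
H(\theta(t))\le tG(\theta(t))+y_0^{1-2\eta+o(1)}.
$$
As $H\ge\pi(w)=y_0^{1-\eta+o(1)}$, it follows that
$$
\tau\le\tau_*\le\frac{H(\theta(t))}{G(\theta(t))}\le\tau\big(1+O(y_0^{-\eta/2})\big).
$$
The remaining assertions follow from Proposition~\ref{extremal} and \eqref{factor}.
\end{proof}

Since $N'$ is increasing, we deduce that
\begin{equation}\label{slope}
N'(t)\sim g\quad\text{and}\quad tg\sim M\qquad\text{uniformly for }t_-\le t\le t_+.
\end{equation}

\section{Gaussian fluctuations: Proofs of Theorems~\ref{main} and~\ref{loc}}\label{sec:clt}

It remains to evaluate the quadratic variation \eqref{W}.

\begin{proposition}\label{overlap}
Let $t=t_-$, and suppose that $s/t\to\beta\in(0,1)$. Then
$$
\frac{\mu(\spn{A_t}\cap\spn{A_t^s})}g\longrightarrow\frac1{1+\sqrt{1-\beta}}\qquad\text{in mean.}
$$
\end{proposition}

\begin{proof}
Write $A=A_t$, $A'=A_t^s$, $F=F(A)$, $F'=F(A')$ and $\theta=\theta(t)$. By \eqref{star} and Proposition~\ref{frozen},
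$$
\E\|\one_F-\one_{y_0}\|=\|\theta-\one_{y_0}\|\ll1,\qquad
q\cdot(\one_F-\one_{y_0})\to0\ \text{ in probability.}
$$
The first bound also holds for $F\cap F'$. Lemma~\ref{local} gives $G(\one_F)/g\to1$ in probability. But $G(\one_F)\le\mu(\spn A)$ and $\E\,\mu(\spn A)\sim g$. Therefore
\begin{equation}\label{mean}
\mu(\spn A)/g\to1\quad\text{and}\quad G(\one_F)/g\to1\qquad\text{in mean.}
\end{equation}
So $\mu(\spn A\cap\spn{A'})$ differs from $G(\one_{F\cap F'})$ by $o(g)$ in mean, and $G(\one_{F\cap F'})/g$ is uniformly integrable.

The variables $q\cdot\one_{F\cap F'}$ and $q\cdot\one_{F\cup F'}$ are increasing functions of the arrivals, so their covariance is non-negative. Their sum $q\cdot\one_F+q\cdot\one_{F'}$ has variance $o(1)$, and hence so does each of them. Now
\begin{equation}\label{gap}
0\le\theta_p-\P(p\in F\cap F')\le\min(\theta_p,1-\theta_p).
\end{equation}
After passing to a subsequence, we may thus suppose that
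\begin{equation}\label{omega}
\sum_pq_p\big(\P(p\in F\cap F')-\theta_p\big)\to\log\omega,\qquad0<\omega\le1.
\end{equation}
Then $q\cdot(\one_{F\cap F'}-\one_{y_0})\to\log\omega$, and $G(\one_{F\cap F'})/g\to\omega$ by Lemma~\ref{local}, both in probability. It suffices to identify $\omega$.

Let $p\asymp y_0$, and put $\lambda=e^{-\gamma}y_0/p$, so that $tgq_p\sim\lambda$. For a large constant $C$, call a row \emph{special} if it contains $p$ and lies in $[1,Cy_0]$. By Lemma~\ref{local}, the expected number of special rows in $A$ is $t\,\partial_pG(\one_{Cy_0})=O_C(1)$. Delete the special rows from $A$ and $A'$. The resulting pair is independent of the deleted rows. Its law is that of $(A,A')$ conditioned on an event of probability $\gg_C1$. So its frozen sets satisfy all the statements of tightness and convergence in probability made above.

Remove $p$ and the primes above $Cy_0$ from these two frozen sets, and call the results $E$ and $E'$. The expected $q$-weight removed from each is at most
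$$
q_p+\sum_{p'>Cy_0}q_{p'}\theta_{p'}\ll1/C+o(1).
$$
Let $C\to\infty$ sufficiently slowly. Then Lemma~\ref{local} gives, in probability,
$$
t\,\partial_pG(\one_E)=\lambda+o(1),\qquad t\,\partial_pG(\one_{E'})=\lambda+o(1),\qquad
t\,\partial_pG(\one_{E\cap E'})=\omega\lambda+o(1).
$$

Let $\Omega$ be the event that $A$ has a row $\{p\}\cup S$ with $S\subseteq E$. Define $\Omega'$ in the same way from $A'$ and $E'$. All such rows are special, and those arriving before time $s$ are common to the two lists. Hence
$$
\P(\Omega)=1-e^{-\lambda}+o(1),\qquad
\P(\Omega\cap\Omega')=1-2e^{-\lambda}+e^{-(2-\beta\omega)\lambda}+o(1).
$$
The event $\Omega$ implies $p\in F$, and the probabilities of these two events differ by $\theta_p-\theta_p^*+o(1)$. The same holds for $\Omega'$ and $F'$. Therefore
$$
\P(p\in F\cap F')-\theta_p=e^{-(2-\beta\omega)\lambda}-e^{-\lambda}+O(|\theta_p-\theta_p^*|)+o(1),
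$$
uniformly for $y_0/K\le p\le Ky_0$, for any fixed $K$.

By \eqref{gap}, the other primes contribute $O(1/K)+o(1)$ to \eqref{omega}. Letting $x\to\infty$ and then $K\to\infty$, we obtain
$$
\log\omega=\int_0^\infty\big(e^{-(2-\beta\omega)\lambda}-e^{-\lambda}\big)\frac{d\lambda}\lambda=-\log(2-\beta\omega).
$$
The only solution with $\omega\le1$ is $\omega=1/(1+\sqrt{1-\beta})$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{loc}]
Note that $\sigma g=\sqrt{(2-\log4)M}$. Fix a real number $v$, and put $t=\tau+v\sigma$. Since $\sigma/\tau=y_0^{-1/2+o(1)}$, we have $t\in[t_-,t_+]$ for large $x$. By \eqref{slope},
$$
N(t)=\pi(w)+(v+o(1))\sigma g.
$$

Stopping the process at $t_-$ instead of $t$ reduces the $\mu$-measure of its span by $N'(t)-N'(t_-)=o(g)$ in mean. So Proposition~\ref{overlap} also holds at time $t$. The integrand in \eqref{W} has mean at most $N'(t)\le2g$. By dominated convergence,
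$$
\frac{W_t}M\longrightarrow\int_0^1\frac{d\beta}{1+\sqrt{1-\beta}}=2-\log4\qquad\text{in mean.}
$$
By Lemma~\ref{mart}(ii), $(\nu(A_t)-N(t))/(\sigma g)$ is asymptotically standard normal. As $L=o(\sigma g)$, \eqref{reduce} gives
\begin{equation}\label{limit}
\lim_{x\to\infty}\P(\widetilde T\le t)=\lim_{x\to\infty}\P\big(\nu(A_t)>\pi(w)\big)
=\frac1{\sqrt{2\pi}}\int_{-\infty}^ve^{-z^2/2}\,dz.
\end{equation}

With high probability, at all times up to $2J$ the number of arrivals differs from the time by at most $J^{2/3}=o(\sigma)$. We may therefore replace $\widetilde T$ by $T$, which proves Theorem~\ref{main}. Theorem~\ref{loc} follows from Propositions~\ref{extremal} and~\ref{frozen}.
\end{proof}

\section{The first square: Proof of Theorem~\ref{size}}\label{sec:size}

Let $t_1$ be the first time at which $\nu(A_t)=\pi(w)+1$. It is $\mathcal G$-measurable, and $\widetilde T\le t_1$. By \eqref{limit}, $t_-<t_1<t_+$ with high probability.

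Lemma~\ref{support}, Proposition~\ref{frozen} and \eqref{mean} give $|R_{t_-}|/M\to1$ in probability. By \eqref{slope}, $\E(|R_{t_+}|-|R_{t_-}|)=o(M)$. The sets $R_t$ increase with $t$, so with high probability
$$
|R_{t_1}|=(1+o(1))M,\qquad|R_{t_1}\setminus R_{t_-}|=o(M).
$$
Two rows of $R_{t_-}$ that are twins at time $t_1$ were already twins at time $t_-$. The expected number of pairs of twins at time $t_-$ is at most $y_0^{1.01}$. So with high probability $A_{t_1}$ has $o(M^2)$ pairs of twins.

A uniformly chosen member of $\ker A_{t_1}$ contains each row of $R_{t_1}$ with probability $\frac12$. For two rows that are not twins, these events are independent. Fix $\epsilon>0$. By Chebyshev's inequality, with high probability only a proportion $o(1)$ of the $2^{\pi(w)+1}$ members of $\ker A_{t_1}$ have size differing from $M/2$ by more than $\epsilon M$.

By Lemma~\ref{hash}, the probability that one of these exceptional members is heavy and has a square product is $o(1)$. By Lemma~\ref{first}, with high probability $I$ is a heavy member of $\ker A_{t_1}$. Hence $\big||I|-M/2\big|\le\epsilon M$ with high probability, which proves Theorem~\ref{size}.

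\end{document}
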